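# Serre's condition $(S_n)$ in local rings with multiplicity at most $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a complete Noetherian local ring which satisfies Serre's condition $(S_n)$ with $n\ge 2$. We prove that $A$ is Cohen–Macaulay if its multiplicity is at most $n$. Huneke showed this in 1982 for rings containing a field, and the mixed characteristic case was left open. We also bound from below the multiplicity and the partial Euler characteristics of every system of parameters of a non-Cohen–Macaulay equidimensional module with $(S_n)$. Examples show that the bounds are sharp.

## 1. Introduction.

Let $(A,\mathfrak m)$ be a Noetherian local ring of multiplicity $\mathrm e(A)$. By a classical theorem of Nagata [N, (40.6)], $A$ is regular when $\mathrm e(A)=1$ and its completion is unmixed. Huneke [Hu] found a counterpart for higher multiplicities: a complete local ring which contains a field, satisfies $(S_n)$ with $n\ge2$, and has multiplicity at most $n$ is Cohen–Macaulay. He surmised that the field is unnecessary. O'Carroll [O] showed that this extension is a stronger form of the syzygy conjecture. Our aim is to prove it.

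**Theorem (1.1).** *Let $A$ be a homomorphic image of a Cohen–Macaulay local ring, for instance a complete Noetherian local ring, and let $n\ge2$. If $A$ satisfies $(S_n)$ and $\mathrm e(A)\le n$, then $A$ is Cohen–Macaulay.*

Huneke's argument regards $A$ as a module of rank $\mathrm e(A)$ over a regular subring. It then applies the direct summand theorem and the syzygy theorem of Evans and Griffith [EG]. Thanks to André [An], both theorems are now available in mixed characteristic. The subring, however, need not exist (Example (4.2)). For this reason Tavanfar [T, Section 2], writing after André's work, records the problem as open even for $n=2$, and treats rings which do have rank two over a regular subring. For Buchsbaum rings the case $n=2$ follows from Goto's theorem [G, Theorem 1.1].

We deduce Theorem (1.1) from a result on modules. Let $M$ be a finitely generated $A$-module of dimension $d$. Let $\underline a=a_1,\dots,a_d$ be a system of parameters of $M$ and $Q=(\underline a)$. The limit closure and the partial Euler characteristics are
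$$Q_M^{\lim}=\bigcup_{j\ge0}\big[(a_1^{j+1},\dots,a_d^{j+1})M:_M(a_1\cdots a_d)^j\big],\qquad 
\chi_i(\underline a;M)=\sum_{j\ge i}(-1)^{j-i}\ell(\mathrm H_j(\underline a;M)).$$
We say that $M$ satisfies $(S_n)$ if $\operatorname{depth}M_{\mathfrak p}\ge\min\{n,\dim M_{\mathfrak p}\}$ for all $\mathfrak p\in\operatorname{Supp}M$.

**Theorem (1.2).** *Let $A$ be a homomorphic image of a Cohen–Macaulay local ring and let $n\ge1$. Suppose that $M$ is equidimensional, satisfies $(S_n)$, and is not Cohen–Macaulay. Then for every system of parameters $\underline a$ of $M$:*

1. $\mathrm e_Q(M)\ge n+\ell(M/Q_M^{\lim})$.
2. $\chi_i(\underline a;M)\ge n+i$ *for* $1\le i<d-\operatorname{depth}M$.

For $M=A$ and $n=1$, assertion (1) is contained in the work of Ma, Quy, and Smirnov [MQS]. When $A$ contains a field, both assertions follow from the syzygy theorem over a Noether normalization. The new case is that of rings containing no field.

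One step of our proof resembles the method of Goto and Sakurai [GS]. To study socle ideals in a Buchsbaum ring $A$ of multiplicity two and positive depth, they embed $A$ in its Cohen–Macaulayfication $B$. The quotient $B/A$ has finite length, and the work consists of comparing lengths modulo parameters, so no coefficient field is needed. In our situation $B$ has to be a complex, but after a localization its difference from the given module still has homology of finite length. We estimate the lengths attached to this difference by realizing them, through Witt vectors, as dimensions of varieties of characteristic $p$.

Section 2 contains the reductions and this estimate (Theorem (2.8)). In Section 3 we prove the two theorems above and draw consequences for integral closures and for multiplicity two. Section 4 gives the examples.

## 2. Preliminaries.

We write $\ell(*)$ for length and $\mathrm e_I(M)$ for the multiplicity of $M$ with respect to $I$. For a bounded complex $C$, we denote by $\mathrm H_i(\underline a;C)$ the homology of the tensor product of $C$ with the Koszul complex, and we define $\chi_i(\underline a;C)$ as for modules.

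Let $\underline a$ be a system of parameters of $M$. Then $\chi_0(\underline a;M)=\mathrm e_Q(M)$, and the last non-zero Koszul homology lies in degree $d-\operatorname{depth}M$. The number $\chi_1(\underline a;M)=\ell(M/QM)-\mathrm e_Q(M)$ is positive unless $M$ is Cohen–Macaulay. See [BH, Sections 1.6 and 4.7].

**(2.1)** We shall use the following theorems.

(a) [EG] Let $S$ be a regular local ring containing a field. Let $N$ be a finitely generated non-free $S$-module with $\operatorname{depth}N_P\ge\min\{n,\operatorname{ht}P\}$ for all primes $P$. Then $\operatorname{rank}N\ge n$.

(b) [HH] Let $\mathcal O$ be an excellent local domain of characteristic $p>0$, and let $\mathcal O^+$ be its integral closure in an algebraic closure of its fraction field. Every system of parameters of $\mathcal O$ is a regular sequence on $\mathcal O^+$.

(c) [Ho1, An] (The monomial theorem.) One has $Q_A^{\lim}\ne A$ for every parameter ideal $Q$ of a Noetherian local ring $A$.

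(d) [N, (38.3)] If $P$ is a prime ideal of a regular local ring $(T,\mathfrak M)$, then $P^{(n)}\subseteq\mathfrak M^n$ for all $n$.

**Lemma (2.2).** *Let $A$ be a homomorphic image of a Cohen–Macaulay local ring. There is a flat local map $A\to A'$ such that $A'$ is complete and $A'/\mathfrak mA'$ is an algebraically closed field. If $M$ is equidimensional and satisfies $(S_n)$, the same holds for $M\otimes_AA'$.*

*Proof.* Write $A=R/J$ with $R$ Cohen–Macaulay. Choose a flat local map $R\to R'$ to a complete Noetherian local ring whose closed fibre is an algebraically closed field, and put $A'=R'/JR'$. The ring $R'$ is Cohen–Macaulay, and hence so are all the fibres of $R\to R'$. Therefore $(S_n)$ ascends, by the formulas for depth and dimension under flat maps.

A minimal prime $P$ of $M\otimes_RR'$ is minimal over $\mathfrak pR'$, where $\mathfrak p=P\cap R$ is a minimal prime of $M$. Thus $\operatorname{ht}P=\operatorname{ht}\mathfrak p$. As $R$ and $R'$ are Cohen–Macaulay of the same dimension, $\dim R'/P=\dim R/\mathfrak p$. ∎

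This extension preserves dimension, depth, lengths, and multiplicities. It commutes with Koszul homology, local cohomology, and limit closure.

For the rest of this section, $k$ is an algebraically closed field and $d\ge1$. Let $V$ be the ring $W(k)$ of Witt vectors if $\operatorname{char}k>0$, and let $V=k[[\pi]]$ otherwise. Put
$$T=V[[X_1,\dots,X_d]].$$
This is a regular local ring of dimension $d+1$. We denote its maximal ideal by $\mathfrak M$, and write $X$ both for the sequence $X_1,\dots,X_d$ and for the ideal it generates.

Call a finitely generated $T$-module $M$ *admissible* if $\ell(M/XM)<\infty$. This condition depends only on the support. It forces $\dim M\le d$, so that $M$ is a torsion module. On admissible modules we use the additive function $\mathrm e_X(M)=\chi_0(X;M)$.

For $n\ge1$, let $\mathcal S_n$ be the class of non-zero admissible modules $M$ such that $\operatorname{depth}M<d$ and
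$$\operatorname{depth}M_P\ge\min\{n,\operatorname{ht}P-1\}\quad\text{for all }P\in\operatorname{Supp}M.\tag{2.3}$$
All associated primes of such a module have height one.

If $A$ is complete with residue field $k$, there is a local map $V\to A$ inducing the identity on $k$; in characteristic zero we send $\pi$ to $0$. Given a system of parameters $\underline a$ of an $A$-module $M$ of dimension $d$, extend this map to $T\to A$ by $X_i\mapsto a_i$. Then $\bar A=A/\operatorname{ann}M$ is module-finite over $T$, and $M$ is admissible. Its depth, local cohomology, Koszul homology, and limit closure are the same over both rings, as are all lengths.

**Lemma (2.4).** *In this situation, a module $M$ satisfying the hypotheses of Theorem (1.2) belongs to $\mathcal S_n$.*

*Proof.* The depth of $M_P$ over $T_P$ is the least of the numbers $\operatorname{depth}M_{\mathfrak p}$, where $\mathfrak p$ runs over the primes of $\bar A$ lying over $P$. Since $\bar A$ is catenary and equidimensional, each such prime satisfies
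$$\dim M_{\mathfrak p}=d-\dim\bar A/\mathfrak p=d-\dim T/P=\operatorname{ht}P-1.$$
This gives (2.3). ∎

For an admissible module $M$ put $\mathrm E^i(M)=\operatorname{Ext}^{i+1}_T(M,T)$ and $M^\vee=\mathrm E^0(M)$. By local duality, the Matlis dual of $\mathrm E^i(M)$ is $\mathrm H^{d-i}_{\mathfrak M}(M)$. The usual criterion for Serre's condition (cf. [S]) takes the following form.

**Lemma (2.5).** *An admissible module $M$ belongs to $\mathcal S_n$ if and only if $\mathrm E^i(M)\ne0$ for some $i\ge1$, and $\operatorname{ht}P\ge n+i+1$ whenever $i\ge1$ and $P\in\operatorname{Supp}\mathrm E^i(M)$.*

*Proof.* Let $P\in\operatorname{Supp}M$. By the Auslander–Buchsbaum formula, the largest $j$ with $\mathrm E^j(M)_P\neq0$ is $j=\operatorname{ht}P-1-\operatorname{depth}M_P$. Inequality (2.3) says that either $j=0$ or $\operatorname{ht}P\ge n+j+1$. The condition $\operatorname{depth}M<d$ says that $j\ge1$ for $P=\mathfrak M$. ∎

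The next lemma replaces a minimal free cover over a Noether normalization.

**Lemma (2.6).** *For every admissible module $M\ne0$ there is an exact sequence*
$$0\to M_1\to U\to M\to0$$
*of admissible modules such that $U$ is Cohen–Macaulay of dimension $d$ and $U/XU\to M/XM$ is bijective. One has $\mathrm H_i(X;M_1)\cong\mathrm H_{i+1}(X;M)$ for all $i\ge0$. If $M\in\mathcal S_n$ and $\operatorname{depth}M\le d-2$, then $M_1\in\mathcal S_{n+1}$ and $\operatorname{depth}M_1=\operatorname{depth}M+1$.*

*Proof.* Write $M=T^\mu/Z$. The image of $Z$ in $V^\mu=T^\mu/XT^\mu$ has finite colength, so it is $V$-free of rank $\mu$. Lift a basis to $Z$, and let $\varphi$ be the square matrix with these columns.

Since $\det\varphi\ne0$, the module $U=\operatorname{Coker}\varphi$ is Cohen–Macaulay of dimension $d$. It maps onto $M$, and $U/XU=M/XM$. Hence $X$ is a $U$-regular sequence, and the long exact sequence of Koszul homology gives the isomorphisms. The last assertion follows from the depth lemma, applied at each prime of $\operatorname{Supp}M_1$. ∎

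We also need a substitute for splitting off free summands.

**Proposition (2.7).** *For every $M\in\mathcal S_n$ there exists $M'\in\mathcal S_n$ with*
$$\mathrm e_X(M')=\mathrm e_X(M)-\ell(M/X_M^{\lim}).$$

*Proof.* Dualizing the sequence of Lemma (2.6), we obtain an exact sequence
$$0\to M^\vee\to U^\vee\to M_1^\vee\to\mathrm E^1(M)\to0$$
and isomorphisms $\mathrm E^i(M_1)\cong\mathrm E^{i+1}(M)$ for $i\ge1$. Let $Y$ be the image of $U^\vee$ in $M_1^\vee$. Then $Y$ agrees with $M_1^\vee$ at all primes of height one. The module $M_1$ is non-zero and its associated primes have height one, so $Y\neq0$.

The Matlis dual of $Y$ is the kernel of $\mathrm H^d_{\mathfrak M}(U)\to\mathrm H^d_{\mathfrak M}(M)$. As $X$ is $U$-regular, the canonical map identifies $U/XU$ with the submodule of $\mathrm H^d_{\mathfrak M}(U)$ killed by $X$. Hence the Matlis dual of $Y/XY$ is the kernel of the canonical map
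$$U/XU=M/XM\longrightarrow\mathrm H^d_{\mathfrak M}(M)=\varinjlim_j M/(X_1^j,\dots,X_d^j)M.$$
It follows that $\ell(Y/XY)=\ell(X_M^{\lim}/XM)$.

Choose a surjection $U'\to Y$ as in Lemma (2.6), and let $g:U'\to M_1^\vee$ be the composite. Take $0\ne f\in T$ killing $U$ and $U'$, and put $R=T/fT$. On $R$-modules the functor $(*)^\vee$ is isomorphic to $\operatorname{Hom}_R(*,R)$. We may therefore define
$$h:M_1\to U'^\vee,\qquad h(m)(u)=g(u)(m).$$
Let $P\in\operatorname{Ass}M_1$. Then $g_P$ is surjective and $R_P$ is an Artinian Gorenstein ring, so $h_P$ is injective. Thus $h$ is injective. Put $M'=\operatorname{Coker}h$, which is an admissible module.

Since $R$ is Gorenstein, $U'^\vee$ is Cohen–Macaulay of dimension $d$ and $U'^{\vee\vee}=U'$. Under this identification $h^\vee=g$. Consequently
$$\mathrm E^1(M')\cong\operatorname{Coker}g\cong\mathrm E^1(M),\qquad \mathrm E^{i+1}(M')\cong\mathrm E^i(M_1)\cong\mathrm E^{i+1}(M)\quad(i\ge1).$$
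Lemma (2.5) now shows that $M'\in\mathcal S_n$. Finally, $U'$ and $U'^\vee$ have equal lengths at primes of height one, and hence equal multiplicities. Therefore
$$\mathrm e_X(M')=\mathrm e_X(U')-\mathrm e_X(M_1)=\ell(X_M^{\lim}/XM)-\big[\ell(M/XM)-\mathrm e_X(M)\big],$$
which is the required value. ∎

The following theorem is the main step of the paper. Its proof follows the pattern of Evans–Griffith [EG] and Bruns [B], in which a height estimate is played against acyclicity over a big Cohen–Macaulay module. We carry this out on Greenberg's realization [Gr] of modules over truncated Witt vectors. The viewpoint that torsion modules over Witt vectors form families over a base of characteristic $p$ is familiar from [Z] and [BS].

**Theorem (2.8).** *Suppose that $\operatorname{char}k=p>0$. Let $C$ be a bounded complex of $T$-modules with homology of finite length. Let $s$ be an integer such that $\mathrm H_i(X;C)=0$ for $i>s$. If $\chi_1(X;C)>0$, then*
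$$\chi_0(X;C)\ge d-s.$$

Here $C$ may have homology in negative degrees.

*Proof.* Put $\beta_i=\ell(\mathrm H_i(X;C))$ and $\chi_i=\chi_i(X;C)$. Since $C\simeq\mathbf R\Gamma_{\mathfrak M}(C)$, we can represent $C$ by a bounded complex of $\mathfrak M$-power torsion modules. A bounded complex with finitely generated homology contains a quasi-isomorphic subcomplex of finitely generated modules. So we may assume that every term of $C$ has finite length. As $d\ge1$, counting the lengths of the terms of the Koszul complex gives $\sum_i(-1)^i\beta_i=0$. Hence $\chi_i=0$ for $i\ll0$.

Let $T_0=W(k)[X_1,\dots,X_d]$ and $S=k[X_1,\dots,X_d]$. Choose $N\ge1$ with $p^NC=0$ and put $\Lambda=T_0/p^NT_0$. Take a resolution $L\to C$ by free $\Lambda$-modules $L_i=\Lambda^{b_i}$ of finite rank, with $L_i=0$ for $i\ll0$.

For an $S$-algebra $D$, make $W(D)$ a $T_0$-algebra by sending $X_j$ to the Teichmüller representative of its image in $D$. The ring $W_N(D)$ of Witt vectors of length $N$ is then a $\Lambda$-algebra. We put
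$$L(D)=L\otimes_\Lambda W_N(D).$$
In Witt coordinates $L_i(D)$ is the set $D^{Nb_i}$, and the differentials are given by polynomials over $S$ which do not depend on $D$. They therefore define morphisms of affine spaces over $S$,
$$\partial_i:\mathbb L_i\to\mathbb L_{i-1},\qquad\mathbb L_i=\mathbb A_S^{Nb_i}.$$

We compare two fibres. First regard $k$ as $S/XS$. Then $L(k)=L/XL$, and $\ell(\mathrm H_i(L(k)))=\beta_i$ because $X$ is $\Lambda$-regular. Next let $K$ be an algebraic closure of the fraction field of $S$. The complex $L[1/X_1]$ is an exact complex of free modules vanishing in low degrees, so it is split exact. As $X_1$ becomes a unit in $W_N(K)$, the complex $L(K)$ is exact.

Let $\rho_i$ be the length over $W(K)$ of the image of the $i$-th differential of $L(K)$. Let $\sigma_i$ be the corresponding length for $L(k)$. Then
$$\rho_i+\rho_{i+1}=Nb_i=\sigma_i+\sigma_{i+1}+\beta_i.$$
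Thus both $y_i=\rho_i-\sigma_i$ and $y_i=\chi_i$ satisfy $y_i+y_{i+1}=\beta_i$ and vanish for $i\ll0$. It follows that
$$\rho_i-\sigma_i=\chi_i\quad\text{for all }i.\tag{2.9}$$

**Claim (2.10).** *Let $F$ be $k$ or $K$. The cycles and the boundaries in $L_i(F)$ are closed subsets of $F^{Nb_i}$, and their dimensions equal their lengths over $W(F)$.*

*Proof of Claim (2.10).* Invertible matrices over $W_N(F)$ act as automorphisms of the underlying affine spaces. Since $W_N(F)$ is a quotient of a discrete valuation ring, we may assume that the differential in question is diagonal. Its kernel and image are then products of ideals $p^jW_N(F)$ with $0\le j\le N$. Such an ideal has length $N-j$. As $F$ is perfect, it consists of the vectors whose first $j$ coordinates vanish. ∎

Let $\Gamma\subseteq\mathbb L_0$ be the closure of the image of $\partial_1$, with its reduced structure. It is an irreducible variety over $k$, it contains the zero section, and $\partial_0$ vanishes on it. Its geometric generic fibre over $S$ is the closure of the set of boundaries in $L_0(K)$. Claim (2.10) therefore gives
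$$\dim\Gamma=d+\rho_1.$$

Let $\Gamma_0$ be the fibre of $\Gamma$ over the origin. It is non-empty, it is cut out in $\Gamma$ by $d$ equations, and its closed points are cycles of $L(k)$. Hence
$$\rho_1\le\dim\Gamma_0\le\sigma_1+\beta_0.$$
The boundaries in $L_0(k)$ form a closed set of dimension $\sigma_1=\rho_1-\chi_1<\rho_1$. So there is a closed point $\gamma\in\Gamma_0$ which is not a boundary. Put $\mathcal O=\mathcal O_{\Gamma,\gamma}$ and $c=\operatorname{ht}X\mathcal O$. By (2.9),
$$c=\dim\mathcal O-\dim\mathcal O/X\mathcal O\ge d+\rho_1-\sigma_1-\beta_0=d-\chi_0.\tag{2.11}$$

**Claim (2.12).** $\mathrm H_i(L(\mathcal O^+))=0$ *for* $i>s-c$.

*Proof of Claim (2.12).* Put $\Omega=W(\mathcal O^+)$. The ring $\mathcal O^+$ is perfect. Hence $\Omega$ is $p$-adically complete and $p$-torsion free, with $\Omega/p\Omega=\mathcal O^+$ and $\Omega/p^N\Omega=W_N(\mathcal O^+)$. In particular $\operatorname{Tor}^{T_0}_j(\Lambda,\Omega)=0$ for $j>0$, so that
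$$L(\mathcal O^+)=L\otimes_{T_0}\Omega\simeq C\otimes^{\mathbf L}_{T_0}\Omega.$$

Let $T_1$ be the localization of $T_0$ at $(p,X)$. Elements of $T_0$ outside $(p,X)$ become units in $\mathcal O^+$, and hence in $\Omega$. Thus $\Omega$ is a $T_1$-algebra, and $L(\mathcal O^+)\simeq G\otimes_{T_1}\Omega$, where $G$ is the minimal free resolution of $C$ over the regular local ring $T_1$.

The complex $G/XG$ is a bounded minimal free complex over $W(k)$, whose homology $\mathrm H_*(X;C)$ has finite length. It is therefore a direct sum of shifts of complexes $W(k)\xrightarrow{p^j}W(k)$ with $j\ge1$. Hence $G_m=0$ for $m>s+1$.

The ideal $X\mathcal O$ contains $c$ elements of a system of parameters. By (2.1)(b) we get $\mathrm H^j_{(p,X)}(\mathcal O^+)=\mathrm H^j_{X\mathcal O}(\mathcal O^+)=0$ for $j<c$. The exact sequence
$$0\to\Omega\xrightarrow{p}\Omega\to\mathcal O^+\to0$$
shows that $p$ acts injectively on $\mathrm H^j_{(p,X)}(\Omega)$ for $j\le c$. These modules are $p$-power torsion, so they vanish.

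Let $\check C$ be the Čech complex of $\Omega$ on $p,X_1,\dots,X_d$. The complex $G$ becomes split exact when any of these elements is inverted. Hence $G\otimes\check C\to G\otimes\Omega$ is a quasi-isomorphism. The module $\mathrm H_i(G\otimes\check C)$ has a finite filtration by subquotients of the modules $G_m\otimes\mathrm H^j_{(p,X)}(\Omega)$ with $m-j=i$. These vanish unless $m\le s+1$ and $j\ge c+1$, in which case $i\le s-c$. ∎

The morphism $\operatorname{Spec}\mathcal O^+\to\Gamma\subseteq\mathbb L_0$ defines a cycle $v\in L_0(\mathcal O^+)$. As $k$ is algebraically closed, the residue map $\mathcal O\to k$ extends to $\mathcal O^+$. The induced map of complexes $L(\mathcal O^+)\to L(k)$ sends $v$ to $\gamma$, so $v$ is not a boundary. Claim (2.12) now gives $c\le s$, and (2.11) yields $\chi_0\ge d-s$. ∎

## 3. Proofs of Theorems (1.1) and (1.2).

We first treat modules whose lower local cohomology has finite length. This is where the comparison with a Cohen–Macaulay object enters.

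**Proposition (3.1).** *Let $A$ be a homomorphic image of a Cohen–Macaulay local ring. Let $M$ be a finitely generated $A$-module of dimension $d$ and depth $t<d$. If $\mathrm H^i_{\mathfrak m}(M)$ has finite length for all $i<d$, then $\mathrm e_{\mathfrak m}(M)\ge t$.*

*Proof.* By Lemma (2.2) we may assume that $A$ is complete with algebraically closed residue field $k$. Choose a system of parameters $\underline a$ of $M$ which generates a reduction of the maximal ideal of $A/\operatorname{ann}M$. Regard $M$ as a $T$-module through $\underline a$, so that $\mathrm e_X(M)=\mathrm e_{\mathfrak m}(M)$.

Suppose that $\operatorname{char}k=0$. Then $M$ is a finitely generated non-free module of rank $\mathrm e_X(M)$ and depth $t$ over $k[[X]]$. By local duality it is free on the punctured spectrum. Hence (2.1)(a) applies.

Suppose that $\operatorname{char}k>0$. The lowest cohomology module of $\mathbf R\mathrm{Hom}_T(M,T)$ is $M^\vee$, in degree one, and all the others have finite length. Dualizing the truncation map $M^\vee[-1]\to\mathbf R\mathrm{Hom}_T(M,T)$, we obtain an exact triangle
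$$C\to M\to B\to C[1],\qquad B=\mathbf R\mathrm{Hom}_T(M^\vee,T)[1],\tag{3.2}$$
where $C$ is a bounded complex with homology of finite length.

Since $M^\vee$ has a finite free resolution and $T/XT=V$, we have
$$\mathrm H_i(X;B)\cong\operatorname{Ext}_T^{1-i}(M^\vee,V).$$
This is zero for $i\ge2$. It is also zero for $i=1$, because $M^\vee/XM^\vee$ has finite length and $V$ is a discrete valuation ring. By (3.2), the map $\mathrm H_i(X;C)\to\mathrm H_i(X;M)$ is thus bijective for $i\ge1$ and injective for $i=0$. Consequently $\mathrm H_i(X;C)=0$ for $i>d-t$, and
$$\chi_1(X;C)=\chi_1(X;M)>0,\qquad\chi_0(X;C)\le\chi_0(X;M)=\mathrm e_X(M).$$
Theorem (2.8) with $s=d-t$ gives $\mathrm e_X(M)\ge t$. ∎

The complex $B$ has local cohomology only in degree $d$, and $C$ is dual to the truncated dualizing complex of [S]. For a non-Cohen–Macaulay Buchsbaum ring $M=A$ of multiplicity two and positive depth, (3.2) is the sequence $0\to A\to B\to A/\mathfrak m\to0$ used in [GS].

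**Theorem (3.3).** *Every $M\in\mathcal S_n$ satisfies $\mathrm e_X(M)\ge n$.*

*Proof.* Let $P$ be a minimal element of the non-empty set $\bigcup_{i\ge1}\operatorname{Supp}\mathrm E^i(M)$. The $T_P$-module $M_P$ has dimension $\operatorname{ht}P-1$ and is not Cohen–Macaulay. By local duality, its lower local cohomology modules have finite length. Its depth is at least $n$ by (2.3). Proposition (3.1) therefore gives $\mathrm e_{PT_P}(M_P)\ge n$.

Let $f_1T,\dots,f_rT$ be the associated primes of $M$, let $l_j$ be the length of $M$ at $f_jT$, and put $f=\prod_jf_j^{l_j}$. By the associativity formula, $\mathrm e_{PT_P}(M_P)$ is the order of $f$ in $T_P$, and $\mathrm e_{\mathfrak M}(M)$ is the order of $f$ in $T$. Hence $f\in P^{(n)}$, and so $f\in\mathfrak M^n$ by (2.1)(d). Thus $\mathrm e_X(M)\ge\mathrm e_{\mathfrak M}(M)\ge n$. ∎

*Proof of Theorem (1.2).* By Lemmas (2.2) and (2.4), we may assume that $A=T$, $\underline a=X$, and $M\in\mathcal S_n$. Assertion (1) is Theorem (3.3) applied to the module $M'$ of Proposition (2.7).

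Let $1\le i<d-\operatorname{depth}M$. Applying Lemma (2.6) $i$ times, we obtain $M_i\in\mathcal S_{n+i}$ with $\mathrm H_j(X;M_i)\cong\mathrm H_{j+i}(X;M)$ for all $j\ge0$. Theorem (3.3) gives
$$\chi_i(X;M)=\mathrm e_X(M_i)\ge n+i,$$
which is assertion (2). ∎

*Proof of Theorem (1.1).* The ring $A$ is catenary and satisfies $(S_2)$, so it is equidimensional [Ha]. By Lemma (2.2) we may assume that its residue field is infinite. Let $Q$ be a minimal reduction of $\mathfrak m$. If $A$ were not Cohen–Macaulay, Theorem (1.2)(1) and (2.1)(c) would give
$$\mathrm e(A)=\mathrm e_Q(A)\ge n+\ell(A/Q_A^{\lim})\ge n+1,$$
contrary to the hypothesis. ∎

The maximal ideal may be replaced by any $\mathfrak m$-primary ideal. The following sharpens, for non-Cohen–Macaulay rings, the inequality $\mathrm e_I(A)\ge\ell(A/\overline I)$ of [MQS], where $\overline I$ denotes the integral closure.

**Corollary (3.4).** *Let $A$ be an equidimensional homomorphic image of a Cohen–Macaulay local ring. Suppose that $A$ satisfies $(S_n)$ with $n\ge1$ and is not Cohen–Macaulay. Then $\mathrm e_I(A)\ge\ell(A/\overline I)+n$ for every $\mathfrak m$-primary ideal $I$.*

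*Proof.* Pass to the completion of $A[Z]_{\mathfrak mA[Z]}$. This preserves both sides of the inequality, and it preserves the hypotheses by the proof of Lemma (2.2). Let $Q$ be a minimal reduction of $I$. By Theorem (1.2) it suffices to show that $Q_A^{\lim}\subseteq\overline Q$. This inclusion is known, and we recall the argument from [Ho2].

Let $z\in Q_A^{\lim}$, and let $D$ be the quotient of $A$ by a minimal prime. By [HH, An], $D$ has an algebra $\mathcal B$ on which every system of parameters is a regular sequence, with $\mathfrak m\mathcal B\ne\mathcal B$. Then $z\in Q\mathcal B$. Since $\mathrm H_{\mathfrak m}^{\dim D}(\mathcal B)\ne0$, local duality gives a non-zero map from $\mathcal B$ to the canonical module of $D$, which embeds in $D$. Choose a $D$-linear map $\phi:\mathcal B\to D$ and $b\in\mathcal B$ with $\phi(b)\neq0$. Then $\phi(b)z^j\in Q^jD$ for all $j$. Thus $z$ is integral over $Q$ modulo every minimal prime, and so $z\in\overline Q$. ∎

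For multiplicity two, the Gorenstein overring on which [GS] rests exists without the Buchsbaum hypothesis. The last assertion below is proved in [T, Section 2] for rings containing a field.

**Corollary (3.5).** *Let $A$ be a complete Noetherian local ring of dimension $d\ge1$ with $\mathrm e(A)\le2$, and let $\mathrm K_A$ be its canonical module. Then $B=\operatorname{Hom}_A(\mathrm K_A,\mathrm K_A)$ is a Gorenstein ring and $\mathrm K_A$ is a Cohen–Macaulay module. If $A$ is an almost complete intersection, then $\operatorname{depth}A\ge d-2$.*

*Proof.* By [Ao, Theorem 3.2], $B$ is a commutative module-finite $A$-algebra with canonical module $\mathrm K_A$. Its local factors $B_j$ have dimension $d$ and satisfy $(S_2)$. The kernel and cokernel of $A\to B$ have dimension less than $d$, so $\sum_j\mathrm e(B_j)\le\mathrm e_{\mathfrak m}(B)=\mathrm e(A)\le2$.

Theorem (1.1) shows that each $B_j$ is Cohen–Macaulay. Having multiplicity at most two, it is Gorenstein. Hence $\mathrm K_A\cong B$ is Cohen–Macaulay.

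If $A$ is an almost complete intersection, write $A=R/yR$ with $R$ a complete intersection of dimension $d$. The exact sequence $0\to\mathrm K_A\to R\xrightarrow{y}R\to A\to0$ gives the bound on the depth. ∎

## 4. Examples.

Our first example, a standard one, shows that the bounds are attained in every characteristic.

**Example (4.1).** Let $n\ge1$ and $i\ge0$. Let $S$ be a regular local ring of dimension $d=n+i+1$ with regular system of parameters $\underline a$. For $1\le j\le d$, the $j$-th syzygy module $Z_j$ of the residue field has rank $\binom{d-1}{j-1}$ and depth $j$, and it is free on the punctured spectrum. Hence $M=Z_n$ satisfies the hypotheses of Theorem (1.2), and
$$\chi_i(\underline a;M)=\operatorname{rank}Z_{d-1}=n+i,\qquad\chi_{i+1}(\underline a;M)=\operatorname{rank}Z_d=1.$$
Since $d-\operatorname{depth}M=i+1$, neither the bound nor the range in Theorem (1.2)(2) can be improved.

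Now take $i=0$ and let $A=S\ltimes Z_n$ be the idealization. This ring has dimension $n+1$ and depth $n$, and it satisfies $(S_n)$. The ideal $Q=\underline aA$ is a reduction of its maximal ideal, so $\mathrm e(A)=\operatorname{rank}_SA=n+1$. Thus Theorem (1.1) is sharp for every $n$. Equality also holds here in Theorem (1.2)(1), and in Corollary (3.4) with $I=\mathfrak m$.

The second example shows that the regular subring required by Huneke's argument can be missing in every dimension and every multiplicity greater than one.

**Example (4.2).** *Let $k$ be a perfect field of characteristic $p>0$, let $d\ge1$ and $e\ge2$, and put*
$$A=W(k)[[X_1,\dots,X_d]]/(p^e-X_1^{e+1}).$$
*Then $A$ is a complete local domain with $\mathrm e(A)=e$. It is not module-finite of rank $e$ over any regular local subring.*

*Proof.* The defining equation has order $e$, and it is irreducible because $e$ and $e+1$ are coprime. Suppose that $(S,\mathfrak n)$ is such a subring. Then
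$$\mathrm e(A)\le\mathrm e_{\mathfrak nA}(A)\le\operatorname{rank}_SA=e,$$
so $\mathfrak nA$ is a reduction of $\mathfrak m$ by Rees's multiplicity theorem [R]. Since $A$ is integral over $S$, we get $\overline{\mathfrak m^j}\cap S=\overline{\mathfrak n^j}=\mathfrak n^j$ for all $j$. In particular $p^e\in\mathfrak n^{e+1}$. The order function of $S$ is a valuation, so $p\in\mathfrak n^2\subseteq\mathfrak m^2$. But the defining equation lies in the square of the maximal ideal of $W(k)[[X_1,\dots,X_d]]$, so $p\notin\mathfrak m^2$. This is a contradiction. ∎
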